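\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,url}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\av}{Av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Hess}{Hess}

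\title[Hypercontractivity for polynomials of Ising models]{Hypercontractivity and chaos decomposition for polynomials of high-temperature Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study polynomials of arbitrary degree in the $N$ spins of an Ising model whose covariance matrix is bounded under all external fields. This includes the Dobrushin regime, the spectral condition, and the ferromagnet on $\mathbb Z^D$ at every $\beta<\beta_c$. Earlier concentration bounds treat a fixed degree $d$, with constants depending on $d$. We show that, if the one-site marginals are bounded below, then every polynomial of degree $d$ satisfies Bonami's inequality $\|f\|_p\leq (Cp)^{d/2}\|f\|_2$ with $C$ independent of both $N$ and $d$, and that the orthogonalized monomials obey Parseval's identity up to a factor $C^d$. We also show that the Dirichlet form of Glauber dynamics is equivalent to $\sum_k k\|f_k\|_2^2$, where $f_k$ is the orthogonal component of $f$ of degree $k$.
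\end{abstract}

\maketitle

\section{Introduction}

The analysis of functions of independent signs rests on three facts about the Fourier--Walsh expansion. The variance of a polynomial is the sum of the squares of its nonconstant coefficients; the degree is the eigenvalue of the natural dynamics; and a polynomial of degree $d$ satisfies $\|f\|_p\leq (p-1)^{d/2}\|f\|_2$ for $p\ge2$, by Bonami~\cite{Bonami}. The last fact gives concentration at the scale of the standard deviation, in all degrees at once. We prove counterparts of all three for the high-temperature Ising model.

Given a symmetric matrix $J$ of couplings and an external field $h\in\R^N$, the Ising distribution on $\Omega_N=\{\pm1\}^N$ is
\[
\pi(\sigma)=\pi_{J,h}(\sigma)=\mathcal Z^{-1}\exp\big[\tfrac12\langle\sigma,J\sigma\rangle+\langle h,\sigma\rangle\big]\,.
\]
The diagonal of $J$ does not affect $\pi$, so after adding a multiple of the identity we may take $J$ to be positive semidefinite. Our high-temperature hypothesis is the one that underlies the functional inequalities of~\cite{BD,CE}.

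\begin{definition*}
The couplings $J$ are \emph{$(L,\chi)$-regular} if $0\preceq J\preceq LI$ and
\[
\cov_{\pi_{tJ,h'}}(\sigma)\preceq\chi I\qquad\mbox{for all $t\in[0,1]$ and $h'\in\R^N$}\,.
\]
\end{definition*}

This holds with $L,\chi$ independent of $N$ in each of the following cases.
\begin{enumerate}[(i)]
\item Dobrushin's condition $\max_i\sum_{j\neq i}|J_{ij}|\leq1-\alpha$, with $L=2$ and $\chi=1/\alpha$, as Glauber dynamics is then contracting (see~\cite{LP}).
\item The spectral condition $L<1$, with $\chi=1/(1-L)$ by~\cite{EKZ} (see also~\cite{BB}). This covers the Sherrington--Kirkpatrick model at $\beta<\frac14$, with high probability.
\item Ferromagnets with bounded $\|J\|$ and bounded zero-field susceptibility, by the inequality of Ding, Song and Sun~\cite{DSS}. By~\cite{ABF}, this covers $\mathbb Z^D$ at every $\beta<\beta_c$.
\end{enumerate}

In case~(i) with $h=0$, Gheissari, Lubetzky and Peres~\cite{GLP} showed that a polynomial of fixed degree $d$ with bounded coefficients has variance $O(N^d)$, and that at $rN^{d/2}$ its tails are $\exp(-cr^{2/d})$ up to a polynomial prefactor; see also~\cite{DDK}. G\"otze, Sambale and Sinulis~\cite{GSS} removed the prefactor. Adamczak, Kotowski, Polaczyk and Strzelecki~\cite{AKPS} then obtained multilevel bounds in terms of tensor norms of the expected derivatives of $f$, under Dobrushin's condition with a bounded field. In these works $d$ is fixed and the constants depend on it. Moreover, the coefficients in the monomial basis do not control the variance: in~\cite{AKPS} there is a cubic form of the one-dimensional model whose squared coefficients sum to order $N^2$ and whose variance has order $N^3$.

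We work instead with orthogonal polynomials. Let $\cP_d$ be the space of polynomials of degree at most $d$, and let $\cH_d$ be the orthogonal complement of $\cP_{d-1}$ in $\cP_d\subset L^2(\pi)$. For $S\subset[N]=\{1,\ldots,N\}$ write $\sigma^S=\prod_{i\in S}\sigma_i$, and let the \emph{Wick monomial} $\wick{\sigma^S}$ be the projection of $\sigma^S$ onto $\cH_{|S|}$. Every function on $\Omega_N$ has a chaos decomposition $f=\sum_{k=0}^Nf_k$ with $f_k\in\cH_k$. Norms are taken with respect to $\pi$.

\begin{maintheorem}\label{thm:poly}
For every $L,\chi,\delta>0$ there exists $C(L,\chi,\delta)>0$ so that the following holds. Let $J$ be $(L,\chi)$-regular and suppose that $\pi=\pi_{J,h}$ satisfies
\begin{equation}\label{eq:marginals}
\delta\leq\pi(\sigma_i=1)\leq1-\delta\qquad\mbox{for all $1\le i\le N$}\,.
\end{equation}
For every $d\geq1$, every nonconstant $f\in\cP_d$ and every $p\geq2$,
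\begin{equation}\label{eq:bonami}
\|f\|_p\leq(Cp)^{d/2}\|f\|_2\,,
\end{equation}
and for every $r>0$,
\begin{equation}\label{eq:tail}
\P_\pi\Big(|f-\E_\pi f|\geq r\sqrt{\var_\pi(f)}\Big)\leq\exp\Big[-d\Big(\frac{r^{2/d}}C-1\Big)\Big]\,.
\end{equation}
Moreover, if $f=\sum_{|S|=d}a_S\,\wick{\sigma^S}$, then
\begin{equation}\label{eq:parseval}
C^{-d}\sum_{|S|=d}a_S^2\leq\var_\pi(f)\leq C^d\sum_{|S|=d}a_S^2\,.
\end{equation}
\end{maintheorem}

Our second result concerns arbitrary functions and arbitrary fields. Heat-bath Glauber dynamics, with each spin updated at rate one, has Dirichlet form
\[
\cE(f,f)=\sum_{i=1}^N\E_\pi\big[\var_\pi(f\mid\sigma_j:j\neq i)\big]\,.
\]

\begin{maintheorem}\label{thm:energy}
For every $L,\chi>0$ there exist $c(L)>0$ and $C(L,\chi)>0$ so that, for all $(L,\chi)$-regular $J$, all $h\in\R^N$ and all $f:\Omega_N\to\R$,
\begin{equation}\label{eq:energy}
c\,\cE(f,f)\leq\sum_{k=1}^Nk\,\|f_k\|_2^2\leq C\,\cE(f,f)\,.
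\end{equation}
The first inequality only requires $0\preceq J\preceq LI$, so it holds at every temperature.
\end{maintheorem}

In Section~\ref{sec:app} we combine the two theorems to obtain a log-Sobolev inequality for $\cE$, with no bound on the local fields.

\begin{remark}
Up to the value of $C$, the dependence on $p$ and $d$ in~\eqref{eq:bonami} is optimal already for independent spins. Condition~\eqref{eq:marginals} is automatic when $h=0$, and it is necessary for~\eqref{eq:bonami}, as $f=\sigma_i-\E_\pi\sigma_i$ shows. Regularity is necessary for~\eqref{eq:energy} to hold uniformly over the measures $\pi_{tJ,h'}$, since the middle term is at least $\var_\pi(f)$. We do not optimize the constants, and our results do not reach the critical temperature.
\end{remark}

\begin{remark}
It was observed in~\cite{GLP} that an external field can destroy the $O(N^d)$ variance bound. By~\eqref{eq:parseval}, Wick ordering restores it in every degree: if $|a_S|\leq K$ then the variance is at most $C^dK^2\binom Nd$. This upper bound does not use~\eqref{eq:marginals}. A different recentering, for fixed $d$, was given in~\cite{GSS}.
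\end{remark}

\begin{remark}
The closest work to Theorem~\ref{thm:energy} is that of Chandrasekaran, Gaitonde, Moitra and Vasilyan~\cite{CGMV}. Using localization schemes, they approximate noise-stable functions of high-temperature models by low-degree polynomials, and they bound all the eigenvalues of Glauber dynamics. Conclusions of both kinds follow from~\eqref{eq:energy}, and we do not claim them as new. What~\eqref{eq:energy} adds is an equivalence of quadratic forms. Indeed,
\begin{equation}\label{eq:sum-dist}
\sum_kk\,\|f_k\|_2^2=\sum_{k\geq0}\dist_{L^2(\pi)}(f,\cP_k)^2\,,
\end{equation}
so $\cE(f,f)$ is comparable to the sum of the squared approximation errors over all degrees.
\end{remark}

The proof of~\eqref{eq:bonami} iterates the moment inequality of Aida and Stroock~\cite{AS}, as do~\cite{GSS,AKPS}. We iterate its differential form, which gains a factor $k!$ at the $k$-th step, and close the resulting estimate by a self-bounding argument. For Theorem~\ref{thm:energy} we observe $\sigma$ through a Gaussian channel and an erasure channel simultaneously, and prove a Bochner inequality for the pair. Its Gaussian half is the computation of Klartag and Putterman~\cite{KP}, which has been applied to polynomial approximation under strongly log-concave measures (see~\cite{GaussRate}; such a result was announced by Bizeul and Klartag). Its erasure half is a form of the local-to-global method for high-dimensional expanders~\cite{AL}. We convert this inequality into an operator bound by a maximum principle in a complex time variable, an idea borrowed from Berndtsson and Lempert~\cite{BL}.

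\section{Concentration for polynomials of every degree}\label{sec:poly}

Throughout, $J$ is $(L,\chi)$-regular and $\kappa=L\chi$. We identify a function on $\Omega_N$ with its multilinear extension to $\R^N$, and write $\partial_Sf=\prod_{i\in S}\partial_if$.

We use stochastic localization in the following standard form (see~\cite{CE}). Let $\sigma\sim\pi$, let $(B_t)$ be an independent Brownian motion in $\R^N$, and set
\[
x=J^{1/2}\sigma\,,\qquad y_t=tx+B_t\,.
\]
By Bayes' rule, the law of $\sigma$ given $(y_s)_{s\le t}$ is $\pi_{(1-t)J,\,h+J^{1/2}y_t}$. In particular, given $y_1$ the spins are independent, with fields
\[
\xi=h+J^{1/2}y_1=h+J\sigma+J^{1/2}B_1\,.
\]
For $g:\Omega_N\to\R$, the conditional mean $M=\E[g\mid y_t]$ is a smooth function of $(t,y_t)$ with bounded derivatives in $y$. Writing $\nabla$ for the gradient in $y$,
\begin{equation}\label{eq:martingale}
\nabla M=\cov(x,g\mid y_t)\,,\qquad dM=\langle\nabla M,dW_t\rangle\,,
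\end{equation}
where $dW_t=dy_t-\E[x\mid y_t]\,dt$ defines a Brownian motion. The next lemma is standard (cf.~\cite{BD,CE}); we include its proof.

\begin{lemma}\label{lem:standard}
Let $r\in[0,1]$, and let $\nu$ be a measure $\pi_{rJ,h'}$, possibly conditioned on the values of some spins. For every $a\in\R^N$,
\begin{align}
\var_\nu\langle a,\sigma\rangle&\leq\chi|a|^2\,,\qquad
\log\E_\nu e^{\langle a,\sigma-\E_\nu\sigma\rangle}\leq\tfrac12\chi|a|^2\,,\label{eq:subgauss}\\
\var_\nu\langle a,\sigma\rangle&\leq e^{\kappa r}\sum_ia_i^2\var_\nu(\sigma_i)\,.\label{eq:corr}
\end{align}
Furthermore, every $F:\Omega_N\to(0,\infty)$ satisfies
\begin{equation}\label{eq:entropy}
\ent_\pi(F)\leq e^\kappa\,\E\big[\ent(F\mid y_1)\big]\,.
\end{equation}
\end{lemma}

\begin{proof}
Conditioning is a limit of large fields, which gives the first bound in~\eqref{eq:subgauss}. The second follows because the Hessian of the log-Laplace transform is a covariance matrix in another field.

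For~\eqref{eq:corr}, run the localization with $\sigma\sim\nu$ and $g=\langle a,\sigma\rangle$ up to time $r$. By~\eqref{eq:martingale} and Cauchy--Schwarz, $V(t)=\E\var(g\mid y_t)$ satisfies $V'=-\E|\nabla M|^2\geq-\kappa V$. At time $r$ the spins are conditionally independent, so $V(r)\leq\sum_ia_i^2\var_\nu(\sigma_i)$.

For~\eqref{eq:entropy}, let $M=\E[F\mid y_t]$. The variational formula for entropy and~\eqref{eq:subgauss} give
\[
\langle a,\nabla M\rangle\leq\ent(F\mid y_t)+\tfrac12\kappa|a|^2M\qquad\mbox{for all $a\in\R^N$}\,,
\]
that is, $|\nabla M|^2/M\leq2\kappa\ent(F\mid y_t)$. By It\^o's formula, the derivative of $\E\ent(F\mid y_t)$ is $-\frac12\E[|\nabla M|^2/M]\geq-\kappa\,\E\ent(F\mid y_t)$.
\end{proof}

We first bound the moments of an arbitrary function by the second moments of its derivatives.

\begin{lemma}\label{lem:moments}
Let $C_0=\frac{16}3e^\kappa$. For every $f:\Omega_N\to\R$ and $p\geq2$,
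\[
\|f\|_p^2\leq\sum_{S\subset[N]}(C_0p)^{|S|}\,\E_\pi(\partial_Sf)^2\,.
\]
\end{lemma}

\begin{proof}
Let $X=\sigma+2Z$, where $Z$ is a standard Gaussian vector independent of $(\sigma,y_1)$. We claim that, for locally Lipschitz $\varphi$ of polynomial growth,
\begin{equation}\label{eq:lsi-X}
\ent\big(\varphi(X)^2\big)\leq2C_0\,\E|\nabla\varphi(X)|^2\,.
\end{equation}
Set $\Phi=\varphi(X)^2$, which we may assume positive by approximation, and $F=\E[\Phi\mid\sigma]$. By~\eqref{eq:entropy} and Jensen's inequality,
\[
\ent\big(\E[\Phi\mid y_1]\big)=\ent(F)-\E\ent(F\mid y_1)\leq(1-e^{-\kappa})\ent(\Phi)\,,
\]
whence $\ent(\Phi)\leq e^\kappa\,\E\ent(\Phi\mid y_1)$. Given $y_1$, the coordinates of $X$ are independent, with densities proportional to $e^{-z^2/8}\cosh(\xi_i+z/4)$. The logarithm of each has second derivative at most $-\frac3{16}$, so~\eqref{eq:lsi-X} follows from the Bakry--\'Emery criterion~\cite{BGL}.

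Let $\psi_k=|\nabla^kf|$ be the Euclidean norm of the $k$-th derivative tensor of $f$, so that $|\nabla\psi_k|\leq\psi_{k+1}$ a.e., and let $m_k(p)=\|\psi_k(X)\|_p^2$. If $\psi_k\not\equiv0$, then~\eqref{eq:lsi-X} for $\varphi=\psi_k^{p/2}$ and H\"older's inequality give, for $p\geq2$,
\[
m_k'(p)=\frac2{p^2}\|\psi_k\|_p^{2-p}\ent(\psi_k^p)\leq C_0\|\psi_k\|_p^{2-p}\,\E\big[\psi_k^{p-2}\psi_{k+1}^2\big]\leq C_0\,m_{k+1}(p)\,,
\]
where all functions are evaluated at $X$. Since $m_{N+1}\equiv0$, repeated integration yields
\[
m_0(p)\leq\sum_{k=0}^N\frac{(C_0(p-2))^k}{k!}\,m_k(2)=\sum_S(C_0(p-2))^{|S|}\,\E(\partial_Sf(X))^2\,.
\]
By multilinearity, $\E(\partial_Sf(X))^2=\sum_{T\supset S}4^{|T\setminus S|}\E_\pi(\partial_Tf)^2$. The right-hand side above is therefore $\sum_T(4+C_0(p-2))^{|T|}\E_\pi(\partial_Tf)^2$, and $4+C_0(p-2)\leq C_0p$. Finally, $f(\sigma)=\E[f(X)\mid\sigma]$, so $\|f\|_p^2\leq m_0(p)$.
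\end{proof}

For polynomials, the derivatives can in turn be bounded by the function itself, provided that we insert the random weights $w_S=\prod_{i\in S}\sech^2(\xi_i)$.

\begin{lemma}\label{lem:weights}
For every $f\in\cP_d$ and $\lambda>0$,
\begin{equation}\label{eq:bernstein}
\sum_S\lambda^{|S|}\,\E\big[w_S(\partial_Sf(\sigma))^2\big]\leq(1+\lambda)^d\|f\|_2^2\,.
\end{equation}
Under~\eqref{eq:marginals}, there exists $C_1(L,\chi,\delta)>0$ such that, for all $S$,
\begin{equation}\label{eq:weights}
\E\big[w_S^{-4}\big]\leq e^{4C_1|S|}\,.
\end{equation}
\end{lemma}

\begin{proof}
Given $y_1$, the products $e_T=\prod_{i\in T}(\sigma_i-\tanh\xi_i)\cosh\xi_i$ form an orthonormal basis. If $f=\sum_{|T|\leq d}\hat f(T)e_T$, then $w_S^{1/2}\partial_Sf=\sum_{T\supset S}\hat f(T)e_{T\setminus S}$. Hence
\[
\sum_S\lambda^{|S|}w_S\,\E[(\partial_Sf)^2\mid y_1]=\sum_T(1+\lambda)^{|T|}\hat f(T)^2\leq(1+\lambda)^d\,\E[f^2\mid y_1]\,,
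\]
and~\eqref{eq:bernstein} follows by averaging.

By~\eqref{eq:subgauss}, $\log\E e^{\langle a,\xi-\E\xi\rangle}\leq\frac12v|a|^2$ with $v=L^2\chi+L$. Thus
\[
\delta\leq\pi(\sigma_i=-1)=\E\big[(1+e^{2\xi_i})^{-1}\big]\leq e^{-2\E\xi_i+2v}\,,
\]
and together with the same bound for $\sigma_i=1$ this gives
\begin{equation}\label{eq:mean-field}
|\E\xi_i|\leq b:=v+\tfrac12\log(1/\delta)\,.
\end{equation}
Since $w_S^{-4}\leq\sum_{\eta\in\{\pm1\}^S}\exp(8\sum_{i\in S}\eta_i\xi_i)$, we get $\E w_S^{-4}\leq(2e^{8b+32v})^{|S|}$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of~\eqref{eq:bonami} and~\eqref{eq:tail}}}]
Let $K_d$ be the supremum of $\|g\|_4/\|g\|_2$ over nonzero $g\in\cP_d$. This is finite, although a priori it may depend on $N$. For $g\in\cP_d$, H\"older's inequality and~\eqref{eq:weights} give
\begin{align*}
\E g^2&\leq\big(\E[w_Sg^2]\big)^{2/3}\big(\E g^4\big)^{1/6}\big(\E w_S^{-4}\big)^{1/6}\\
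&\leq\big(K_d\,e^{C_1|S|}\,\E[w_Sg^2]\big)^{2/3}\big(\E g^2\big)^{1/3}\,.
\end{align*}
That is, $\E g^2\leq K_de^{C_1|S|}\E[w_Sg^2]$. Apply this to $g=\partial_Sf$ in Lemma~\ref{lem:moments}, and use~\eqref{eq:bernstein} with $\lambda=C_0e^{C_1}p$. For every $f\in\cP_d$ we obtain
\begin{equation}\label{eq:self-bound}
\|f\|_p^2\leq K_d\,(1+C_0e^{C_1}p)^d\,\|f\|_2^2\,.
\end{equation}
The case $p=4$ says that $K_d^2\leq K_d(1+4C_0e^{C_1})^d$, so $K_d\leq(1+4C_0e^{C_1})^d$. Substituting this in~\eqref{eq:self-bound} proves~\eqref{eq:bonami}.

Next, apply~\eqref{eq:bonami} to $f-\E_\pi f$ with $p=r^{2/d}/(eC)$. If $p\geq2$, then by Markov's inequality the probability in~\eqref{eq:tail} is at most $e^{-dp/2}$. If $p<2$, it is at most $1\le e^{d-dp/2}$. This proves~\eqref{eq:tail}, with $2eC$ in place of $C$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of the lower bound in~\eqref{eq:parseval}}}]
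For $|S|=d$ we have $\partial_Sf\equiv a_S$. Dividing~\eqref{eq:bernstein} by $\lambda^d$ and letting $\lambda\to\infty$ gives $\sum_Sa_S^2\,\E w_S\leq\|f\|_2^2=\var_\pi(f)$. By Jensen's inequality and~\eqref{eq:weights}, $\E w_S\geq e^{-C_1d}$.
\end{proof}

\section{Degree and energy for general functions}\label{sec:energy}

Let $\cN$ be the \emph{number operator} on $L^2(\pi)$, defined by $\cN f=\sum_kkf_k$. Write $\sigma_S$ for the restriction of $\sigma$ to $S$, and $\sigma_{-i}$ for $\sigma_{[N]\setminus\{i\}}$. We begin with the easier half of Theorem~\ref{thm:energy}.

\begin{proof}[\textbf{\emph{Proof of the first inequality in~\eqref{eq:energy}}}]
Given $y_1$ the spins are independent. In the notation of Lemma~\ref{lem:weights},
\[
\sum_i\sech^2(\xi_i)\,\E[(\partial_if)^2\mid y_1]=\sum_T|T|\hat f(T)^2=\sum_{k\geq0}\min_{P\in\cP_k}\E[(f-P)^2\mid y_1]\,.
\]
By~\eqref{eq:sum-dist}, the expectation of the right-hand side is at most $\langle f,\cN f\rangle$. On the other hand, $\cE(f,f)=\sum_i\E[\sech^2(\ell_i)(\partial_if)^2]$, where $\ell_i=h_i+\sum_{j\neq i}J_{ij}\sigma_j$ is the local field at $i$. As $\xi_i-\ell_i=J_{ii}\sigma_i+(J^{1/2}B_1)_i$, we have $\E[|\xi_i-\ell_i|\mid\sigma]\leq L+\sqrt L$. The function $\log\sech^2$ is $2$-Lipschitz, so by Jensen's inequality
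\[
\E[\sech^2(\xi_i)\mid\sigma]\geq e^{-2(L+\sqrt L)}\sech^2(\ell_i)\,.\qedhere
\]
\end{proof}

For the other half we reveal, in addition to $y_t$, each spin independently with probability $\theta$. For $g:\Omega_N\to\R$ and $S\subset[N]$, let
\[
M_S=M_S^g=\E[g\mid y_t,\sigma_S]\,,\qquad q_S(t)=\E M_S^2\,,\qquad u(t,\theta)=\av_\theta q_S(t)\,,
\]
where $\av_\theta$ is the average over $S$ with weights $\theta^{|S|}(1-\theta)^{N-|S|}$. Define a symmetric operator $A(s)$ on $L^2(\pi)$ by
\[
\langle g,A(s)g\rangle=u(s,s)\,.
\]
It is smooth in $s>0$, and $A(1)=I$. When $J=0$ it is the usual noise operator $s^{\cN}$. In general it need not commute with $\cN$, but we will show the following.

\begin{proposition}\label{prop:noise}
There exist $C(\kappa)>0$ and a function $\rho:(0,1]\to(0,1]$, with $\rho(s)\leq Cs$, $\rho(1)=1$ and left derivative $\rho'(1)\geq1/C$, such that
\[
A(s)\preceq\rho(s)^{\cN}\qquad\mbox{for all $0<s\leq1$}\,.
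\]
\end{proposition}

The degree enters the proof only through the next lemma, in which the implicit constant is allowed to depend on everything except $s$.

\begin{lemma}\label{lem:vanishing}
If $g\in\cH_k$, then $\langle g,A(s)g\rangle=O(s^k)$ as $s\to0$.
\end{lemma}

\begin{proof}
Sets with $|S|\geq k$ have weight at most $s^k$, so it suffices to show that $q_S(t)=O(t^m)$ when $m=k-|S|\geq1$. Let $Z$ be a standard Gaussian vector and $\Lambda=\exp(\sqrt t\langle Z,x\rangle-t|x|^2/2)$. A change of measure gives
\[
q_S(t)=\sum_{\tau\in\{\pm1\}^S}\E_Z\bigg[\frac{\E_\pi[g\,\mathbf 1\{\sigma_S=\tau\}\Lambda]^2}{\E_\pi[\mathbf 1\{\sigma_S=\tau\}\Lambda]}\bigg]\,.
\]
In the Taylor expansion of $\Lambda$ in $\sqrt t$, the coefficient of $t^{j/2}$ is a polynomial of degree at most $j$ in $\sigma$. The indicator has degree $|S|$ and $g\perp\cP_{k-1}$, so the terms with $j<m$ contribute nothing. For $t\leq1$ and some constant $K$, the numerator is thus at most $Kt^me^{K|Z|}$, while the denominator is at least $K^{-1}e^{-K|Z|}$.
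\end{proof}

The main estimate is a Bochner inequality for the two observations. Let
\[
D=s\frac d{ds}\,,\qquad\epsilon(s)=\kappa e^\kappa+\Big(\frac{\kappa e^\kappa}{1-s}\Big)^{1/2}\,.
\]
What matters about $\epsilon$ is that it is integrable on $(0,1)$. This is the reason for using both observations: the Gaussian one removes the interaction by the time the last spins are revealed.

\begin{lemma}\label{lem:bochner}
For $0<s<1$ and all $g,g':\Omega_N\to\R$,
\[
\big\langle g,(D^2A+s\epsilon\,DA)g\big\rangle+2\langle g,(DA)g'\rangle+\langle g',Ag'\rangle\geq0\,.
\]
\end{lemma}

\begin{proof}
Write $\E_S,\var_S,\cov_S$ for conditioning on $(y_t,\sigma_S)$. For a function $\Psi$ of sets, let $\vartheta\Psi_S=\sum_{i\in S}(\Psi_S-\Psi_{S\setminus i})$. Russo's formula reads
\begin{equation}\label{eq:russo}
\av_\theta(\vartheta\Psi_S)=\theta\,\partial_\theta\av_\theta\Psi_S\,.
\end{equation}
Let $p_S(y)$ be the density of $y_t$ given $\sigma_S$, and let $\Delta_S=-\sum_j\partial_{y_j}^2-\langle\nabla\log p_S,\nabla\rangle$. Then $\E[\Phi\,\Delta_S\Phi']=\E\langle\nabla\Phi,\nabla\Phi'\rangle$ for functions of $(y_t,\sigma_S)$ that are bounded with bounded derivatives in $y$. Set
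\[
G_S=t\,\Delta_SM_S+\vartheta M_S\,,\qquad M_S=M_S^g\,.
\]
We will expand the inequality $\av_\theta\E(G_S+M_S^{g'})^2\geq0$ at $t=\theta=s$.

By~\eqref{eq:martingale}, applied to $\pi(\cdot\mid\sigma_S)$, we have $q_S'=\E|\nabla M_S|^2$. Moreover $\E[M^g_{S\setminus i}M^{g'}_S]=\E[M^g_{S\setminus i}M^{g'}_{S\setminus i}]$. Polarizing the first identity and using~\eqref{eq:russo},
\begin{equation}\label{eq:first-order}
\av_s\E\big[G_SM_S^{g'}\big]=\langle g,(DA)g'\rangle\,.
\end{equation}
It remains to bound $\E G_S^2$, which consists of three terms. Let $\phi_S=\langle\nabla M_S,x\rangle$. Given $(y_t,\sigma_S)$, this is a linear function of $\sigma$.

\smallskip\noindent\emph{The Gaussian term.}
The function $M_S$ is annihilated by $\partial_t+\frac12\sum_j\partial_{y_j}^2+\langle\E_Sx,\nabla\rangle$, and the Jacobian of $\E_Sx$ in $y$ is $\Sigma=\cov_S(x)$. Differentiating this equation in $y$ gives $d\nabla M_S=(\Hess M_S)\,dW_t-\Sigma\nabla M_S\,dt$, where $W$ is now the innovation process given $\sigma_S$. Since $\langle\nabla M_S,\Sigma\nabla M_S\rangle=\var_S(\phi_S)$,
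\[
q_S''=\E|\Hess M_S|^2-2\,\E\var_S(\phi_S)\,.
\]
Also $-\Hess\log p_S=t^{-1}I-\Sigma$, so the integrated Bochner formula~\cite{BGL} reads
\[
\E(\Delta_SM_S)^2=\E|\Hess M_S|^2+t^{-1}q_S'-\E\var_S(\phi_S)\,.
\]
Therefore
\begin{equation}\label{eq:term1}
t^2\,\E(\Delta_SM_S)^2=(t\partial_t)^2q_S+t^2\,\E\var_S(\phi_S)\,.
\end{equation}

\smallskip\noindent\emph{The erasure term.}
Expanding the square,
\[
\E(\vartheta M_S)^2=\vartheta q_S+\sum_{i\neq j\in S}\big(q_S-q_{S\setminus i}-q_{S\setminus j}+\E[M_{S\setminus i}M_{S\setminus j}]\big)\,.
\]
The same expression, with $q_{S\setminus\{i,j\}}$ in place of the last expectation, equals $\vartheta^2q_S$. Hence
\begin{equation}\label{eq:term2}
\E(\vartheta M_S)^2=\vartheta^2q_S+\sum_{i\neq j\in S}\E\cov_{S\setminus\{i,j\}}(M_{S\setminus i},M_{S\setminus j})\,.
\end{equation}

\smallskip\noindent\emph{The mixed term.}
Integrating by parts,
\begin{align*}
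\E[\Delta_SM_S\cdot\vartheta M_S]&=\sum_{i\in S}\E\langle\nabla M_S,\nabla M_S-\nabla M_{S\setminus i}\rangle\\
&=\vartheta q_S'+\sum_{i\in S}\E\langle\nabla M_{S\setminus i},\nabla M_{S\setminus i}-\nabla M_S\rangle\,.
\end{align*}
Since $\nabla M_S=\cov_S(x,g)$, the law of total covariance gives $\nabla M_{S\setminus i}=\E_{S\setminus i}\nabla M_S+\cov_{S\setminus i}(x,M_S)$. Thus
\begin{equation}\label{eq:term3}
\E[\Delta_SM_S\cdot\vartheta M_S]=\vartheta q_S'+\sum_{i\in S}\E\cov_{S\setminus i}(\phi_{S\setminus i},M_S)\,.
\end{equation}

\smallskip
Now average~\eqref{eq:term1}--\eqref{eq:term3} over $S$, at $t=\theta=s$. By~\eqref{eq:russo}, the terms involving $q$ add up to $(t\partial_t+\theta\partial_\theta)^2u=\langle g,(D^2A)g\rangle$. In the remaining terms, take the conditioning set as the new variable $S$; each index removed from $S$ produces a factor $s/(1-s)$. We obtain
\begin{equation}\label{eq:bochner}
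\av_s\E G_S^2=\langle g,(D^2A)g\rangle+s^2\av_s\E R_S\,,
\end{equation}
where
\begin{align*}
R_S=\var_S(\phi_S)&+\frac2{1-s}\sum_{i\notin S}\cov_S(\phi_S,M_{S\cup i})\\
&+\frac1{(1-s)^2}\sum_{i\neq j\notin S}\cov_S(M_{S\cup i},M_{S\cup j})\,.
\end{align*}
To bound $R_S$, let $U^2=|\nabla M_S|^2$ and $V^2=(1-s)^{-1}\sum_{i\notin S}\var_S(M_{S\cup i})$. By~\eqref{eq:russo} and the same change of variable,
\begin{equation}\label{eq:UV}
s\av_s\E[U^2+V^2]=\langle g,(DA)g\rangle\,.
\end{equation}
Given $(y_s,\sigma_S)$, the law of $\sigma$ is of the form covered by Lemma~\ref{lem:standard} with $r=1-s$, and $M_{S\cup i}$ is an affine function of $\sigma_i$. Hence
\[
\var_S(\phi_S)\leq\kappa U^2\,,\qquad\var_S\Big(\sum_{i\notin S}M_{S\cup i}\Big)\leq e^{\kappa(1-s)}(1-s)V^2\,,
\]
and by Cauchy--Schwarz,
\[
R_S\leq\kappa U^2+2\Big(\frac{\kappa e^\kappa}{1-s}\Big)^{1/2}|UV|+\frac{e^{\kappa(1-s)}-1}{1-s}V^2\leq\epsilon(s)(U^2+V^2)\,.
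\]
With~\eqref{eq:bochner} and~\eqref{eq:UV}, this gives $\av_s\E G_S^2\leq\langle g,(D^2A+s\epsilon\,DA)g\rangle$. The lemma now follows from~\eqref{eq:first-order}.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:noise}}}]
We first remove the error term by a change of time. Let
\[
I(s)=\int_0^s\epsilon(a)\,da\,,\qquad r(s)=-\int_s^1e^{-I(a)}\frac{da}a\,,\qquad\rho(s)=e^{r(s)}\,.
\]
Then $r$ is an increasing bijection from $(0,1]$ to $(-\infty,0]$. We have $\rho'(1)=e^{-I(1)}$, and
\[
0\leq r(s)-\log s\leq\int_0^1I(a)\frac{da}a<\infty\,,
\]
so $s\leq\rho(s)\leq C(\kappa)s$. Regard $A$ as a function of $r$, and denote its derivatives in $r$ by $A_r$ and $A_{rr}$. Since $d/dr=e^{I(s)}D$,
\[
A_r=e^{I(s)}DA\,,\qquad A_{rr}=e^{2I(s)}(D^2A+s\epsilon\,DA)\,.
\]
Lemma~\ref{lem:bochner}, applied to $e^{I(s)}g$ and $g'$, says that
\begin{equation}\label{eq:block}
\begin{pmatrix}A_{rr}&A_r\\A_r&A\end{pmatrix}\succeq0\qquad\mbox{for $r<0$}\,.
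\end{equation}
This matrix is real and symmetric, so~\eqref{eq:block} also holds on complex vectors.

Fix $g=\sum_kg_k$. For $z=r+\mathrm i\alpha$ with $r\leq0$, set
\[
\gamma(z)=e^{-z\cN/2}g=\sum_ke^{-kz/2}g_k\,,\qquad\Gamma(z)=\langle\gamma(z),A\,\gamma(z)\rangle\,,
\]
where $A$ is evaluated at $r$ and the inner product is Hermitian. Since $\gamma$ is holomorphic, the Laplacian of $\Gamma$ is
\[
4\,\partial_z\partial_{\bar z}\Gamma=\langle\gamma,A_{rr}\gamma\rangle+4\operatorname{Re}\langle\gamma,A_r\gamma'\rangle+4\langle\gamma',A\gamma'\rangle\,.
\]
This is the form~\eqref{eq:block} evaluated at $(\gamma,2\gamma')$, so $\Gamma$ is subharmonic in $\{r<0\}$. It is continuous up to the line $r=0$, on which it equals $\sum_k\|g_k\|_2^2=\|g\|_2^2$, and it is periodic in $\alpha$. It is also bounded: by the triangle inequality, Lemma~\ref{lem:vanishing} and the bound $s\leq e^r$,
\[
\Gamma(z)^{1/2}\leq\sum_ke^{-kr/2}\langle g_k,A(s)g_k\rangle^{1/2}=O(1)\qquad\mbox{as $r\to-\infty$}\,.
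\]
For each $\eta>0$, the maximum principle therefore applies to $\Gamma+\eta r$ on the half-cylinder. Letting $\eta\to0$ gives $\Gamma\leq\|g\|_2^2$. At $\alpha=0$, as $g$ was arbitrary, this says that $e^{-r\cN/2}A\,e^{-r\cN/2}$ is at most the identity, i.e., $A(s)\preceq\rho(s)^{\cN}$.
\end{proof}

The two remaining inequalities come from the two ends of the interval $(0,1]$.

\begin{proof}[\textbf{\emph{Proof of the second inequality in~\eqref{eq:energy}}}]
Proposition~\ref{prop:noise} is an equality at $s=1$, so comparing left derivatives there gives $A'(1)\succeq\rho'(1)\cN$. With $g=f$, the value $u(t,1)=\|f\|_2^2$ does not depend on $t$. Thus
\[
\langle f,A'(1)f\rangle=\partial_\theta u(1,1)=\sum_i\E\var(f\mid y_1,\sigma_{-i})\leq\cE(f,f)\,,
\]
where the last step holds because further conditioning decreases the expected variance. Hence $\langle f,\cN f\rangle\leq C(\kappa)\,\cE(f,f)$.
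\end{proof}

\begin{proof}[\textbf{\emph{Proof of the upper bound in~\eqref{eq:parseval}}}]
Take $g=f\in\cH_d$. For every $S$ we have $q_S(s)\geq\|\E_\pi[f\mid\sigma_S]\|_2^2\geq\langle f,\sigma^S\rangle^2$. By Proposition~\ref{prop:noise},
\[
s^d(1-s)^{N-d}\sum_{|S|=d}\langle f,\sigma^S\rangle^2\leq\langle f,A(s)f\rangle\leq(Cs)^d\|f\|_2^2\,.
\]
Letting $s\to0$ gives $\sum_{|S|=d}\langle f,\sigma^S\rangle^2\leq C^d\|f\|_2^2$. Since $\sigma^S-\wick{\sigma^S}\in\cP_{d-1}$ is orthogonal to $f$,
\[
\|f\|_2^2=\sum_{|S|=d}a_S\langle f,\sigma^S\rangle\leq C^{d/2}\|f\|_2\Big(\sum_{|S|=d}a_S^2\Big)^{1/2}\,.\qedhere
\]
\end{proof}

\section{An application to Glauber dynamics}\label{sec:app}

The log-Sobolev inequalities of~\cite{BB,BD} are stated for the unweighted form $\sum_i\E_\pi(\partial_if)^2$. The ratio of this form to $\cE(f,f)$ can be arbitrarily large when the local fields $\ell_i$ are unbounded, as they are in the Sherrington--Kirkpatrick model. For $\cE$ itself, the spectral condition yields a Poincar\'e inequality~\cite{EKZ} and a modified log-Sobolev inequality~\cite{AJKPV}. The latter controls total variation, whereas uniform mixing calls for the full log-Sobolev inequality. Our two theorems supply it through the semigroup generated by $\cN$.

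\begin{theorem}\label{thm:lsi}
Under the hypotheses of Theorem~\ref{thm:poly}, there exists $C(L,\chi,\delta)>0$ such that every $f:\Omega_N\to\R$ satisfies
\[
\ent_\pi(f^2)\leq C\,\cE(f,f)\,.
\]
Consequently, the transition kernel $P_t$ of continuous-time Glauber dynamics has $\max_{\sigma,\sigma'}|P_t(\sigma,\sigma')/\pi(\sigma')-1|\leq\frac14$ for all $t\geq C\log(2N)$.
\end{theorem}

\begin{proof}
Let $\tau=1/(4\sqrt C)$, where $C\ge1$ is the constant in~\eqref{eq:bonami}. That inequality extends to complex polynomials, since $\|f\|_4^2\leq\|\operatorname{Re}f\|_4^2+\|\operatorname{Im}f\|_4^2$. Hence
\[
\|\tau^{\cN}f\|_4\leq\sum_k2^{-k}\|f_k\|_2\leq2\|f\|_2\,.
\]
The operators $\tau^{\mathrm i\alpha\cN}$ are unitary for real $\alpha$. Stein's interpolation theorem~\cite{Stein} then gives, for $0\leq\theta\leq1$,
\[
\|\tau^{\theta\cN}f\|_{p(\theta)}\leq2^\theta\|f\|_2\,,\qquad\frac1{p(\theta)}=\frac12-\frac\theta4\,.
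\]
This is an equality at $\theta=0$. Differentiating there, with $p'(0)=1$, yields
\[
\ent_\pi(f^2)\leq4\log(1/\tau)\,\langle f,\cN f\rangle+4\log2\,\|f\|_2^2\,.
\]
Apply this to $\bar f=f-\E_\pi f$, and use Rothaus' inequality $\ent_\pi(f^2)\leq\ent_\pi(\bar f^2)+2\|\bar f\|_2^2$ (see~\cite{BGL}). As $\|\bar f\|_2^2\leq\langle f,\cN f\rangle$, the entropy of $f^2$ is at most a constant times $\langle f,\cN f\rangle$. Theorem~\ref{thm:energy} bounds this by a constant times $\cE(f,f)$.

By~\cite{DSC}, a reversible chain satisfying this inequality mixes uniformly in time of order $C(1+\log_+\log(1/\pi_{\min}))$, where $\pi_{\min}=\min_\sigma\pi(\sigma)$. Finally, $h=\E\xi-J\,\E_\pi\sigma$, so~\eqref{eq:mean-field} gives $|\langle h,\sigma\rangle|\leq(b+L)N$ for all $\sigma$. Since also $0\leq\langle\sigma,J\sigma\rangle\leq LN$, we have $\log(1/\pi_{\min})=O(N)$.
\end{proof}

\begin{thebibliography}{99}

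\bibitem{AKPS}
R.~Adamczak, M.~Kotowski, B.~Polaczyk, and M.~Strzelecki.
A note on concentration for polynomials in the Ising model.
\emph{Electron. J. Probab.}, 24, 2019.

\bibitem{AS}
S.~Aida and D.~Stroock.
Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities.
\emph{Math. Res. Lett.}, 1:75--86, 1994.

\bibitem{ABF}
M.~Aizenman, D.~J. Barsky, and R.~Fern\'andez.
The phase transition in a general class of Ising-type models is sharp.
\emph{J. Stat. Phys.}, 47:343--374, 1987.

\bibitem{AL}
V.~L. Alev and L.~C. Lau.
Improved analysis of higher order random walks and applications.
In \emph{Proc. STOC}, 2020.

\bibitem{AJKPV}
N.~Anari, V.~Jain, F.~Koehler, H.~T. Pham, and T.-D. Vuong.
Entropic independence: optimal mixing of down-up random walks.
In \emph{Proc. STOC}, 2022.

\bibitem{BGL}
D.~Bakry, I.~Gentil, and M.~Ledoux.
\emph{Analysis and Geometry of Markov Diffusion Operators}.
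Springer, 2014.

\bibitem{BB}
R.~Bauerschmidt and T.~Bodineau.
A very simple proof of the LSI for high temperature spin systems.
\emph{J. Funct. Anal.}, 276:2582--2588, 2019.

\bibitem{BD}
R.~Bauerschmidt and B.~Dagallier.
Log-Sobolev inequality for near critical Ising models.
\emph{Comm. Pure Appl. Math.}, 77, 2024.

\bibitem{BL}
B.~Berndtsson and L.~Lempert.
A proof of the Ohsawa--Takegoshi theorem with sharp estimates.
\emph{J. Math. Soc. Japan}, 68:1461--1472, 2016.

\bibitem{Bonami}
A.~Bonami.
\'Etude des coefficients de Fourier des fonctions de $L^p(G)$.
\emph{Ann. Inst. Fourier}, 20:335--402, 1970.

\bibitem{CGMV}
G.~Chandrasekaran, J.~Gaitonde, A.~Moitra, and A.~Vasilyan.
Low-degree learning from localization schemes.
Preprint, arXiv:2604.06109.

\bibitem{CE}
Y.~Chen and R.~Eldan.
Localization schemes: a framework for proving mixing bounds for Markov chains.
In \emph{Proc. FOCS}, 2022.

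\bibitem{DDK}
C.~Daskalakis, N.~Dikkala, and G.~Kamath.
Concentration of multilinear functions of the Ising model with applications to network data.
In \emph{Proc. NeurIPS}, 2017.

\bibitem{DSC}
P.~Diaconis and L.~Saloff-Coste.
Logarithmic Sobolev inequalities for finite Markov chains.
\emph{Ann. Appl. Probab.}, 6:695--750, 1996.

\bibitem{DSS}
J.~Ding, J.~Song, and R.~Sun.
A new correlation inequality for Ising models with external fields.
\emph{Probab. Theory Related Fields}, 186:477--492, 2023.

\bibitem{EKZ}
R.~Eldan, F.~Koehler, and O.~Zeitouni.
A spectral condition for spectral gap: fast mixing in high-temperature Ising models.
\emph{Probab. Theory Related Fields}, 182:1035--1051, 2022.

\bibitem{GaussRate}
Gaussian-rate polynomial approximation for strongly log-concave measures.
Preprint, arXiv:2612.44755.

\bibitem{GLP}
R.~Gheissari, E.~Lubetzky, and Y.~Peres.
Concentration inequalities for polynomials of contracting Ising models.
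\emph{Electron. Commun. Probab.}, 23, 2018.

\bibitem{GSS}
F.~G\"otze, H.~Sambale, and A.~Sinulis.
Higher order concentration for functions of weakly dependent random variables.
\emph{Electron. J. Probab.}, 24, 2019.

\bibitem{KP}
B.~Klartag and E.~Putterman.
Spectral monotonicity under Gaussian convolution.
\emph{Ann. Fac. Sci. Toulouse Math.}, 32, 2023.

\bibitem{LP}
D.~A. Levin and Y.~Peres.
\emph{Markov Chains and Mixing Times}.
American Mathematical Society, second edition, 2017.

\bibitem{Stein}
E.~M. Stein.
Interpolation of linear operators.
\emph{Trans. Amer. Math. Soc.}, 83:482--492, 1956.

\end{thebibliography}

\end{document}
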